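\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\title[Spectral gaps in the supercritical regime]{Exponential decay of the spectral gaps of supercritical quasi-periodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{abstract}
The spectral gaps of an analytic one-frequency Schr\"odinger operator are shown to decay exponentially in their label near every energy at which the Lyapunov exponent $L$ and the acceleration $\omega$ satisfy $L>2\omega\beta(\alpha)$. If $\beta(\alpha)=0$, the rate is at least $L/\omega^2$, and the constant $1/\omega^2$ is optimal for every $\omega$. Consequently, exponential decay holds on the whole spectrum at large coupling when $\beta(\alpha)<\infty$, and for typical analytic potentials when $\beta(\alpha)=0$.
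\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the operators
\begin{equation}\label{op}
(H_{f,\alpha,x}\phi)_n=\phi_{n+1}+\phi_{n-1}+f(x+n\alpha)\phi_n
\end{equation}
on $\ell^2(\Z)$, where $f:\R/\Z\to\R$ is analytic and $\alpha$ is irrational. Write $\Sigma$ for the spectrum and $\mathcal N$ for the integrated density of states. On a bounded component of $\R\setminus\Sigma$ one has $\mathcal N\equiv m\alpha \bmod 1$ for a unique integer $m\ne0$ \cite{JM}. That component is the gap $G_m$ with label $m$, and $|G_m|$ is its length. The arithmetic of the frequency enters through
\[
\beta(\alpha)=\limsup_{k\to\infty}\frac{-\ln\|k\alpha\|}{k},\qquad \|x\|=\dist(x,\Z).
\]

Let $L(E)$ be the Lyapunov exponent and let $\omega(E)\in\{0,1,2,\dots\}$ be Avila's acceleration (see Section 2.1). Following \cite{Global}, an energy $E\in\Sigma$ is supercritical if $L(E)>0$, subcritical if $L(E)=\omega(E)=0$, and critical otherwise. Typical analytic potentials have no critical energies. So the question of how fast $|G_m|$ decays has a subcritical half and a supercritical half.

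The subcritical half has been studied by reducibility. Small potentials with Diophantine frequencies were treated by Moser and P\"oschel \cite{MP}, Hadj Amor \cite{Amor}, and Damanik and Goldstein \cite{DG}. Leguil, You, Zhao and Zhou \cite{LYZZ} proved exponential decay on the subcritical spectrum of typical potentials when $\beta(\alpha)=0$. Liu and Shi \cite{LS} proved it at weak coupling for Liouville frequencies, provided that $\beta(\alpha)$ is small compared with the width of analyticity. For the noncritical almost Mathieu operator with Diophantine frequency, Ge, You and Zhou \cite{GYZ} found the exact rate.

Aubry duality carries these results to the supercritical almost Mathieu operator. For general supercritical operators, with suitable Diophantine frequencies, Goldstein and Schlag \cite{GS11} described how resonances create gaps, and Damanik, Goldstein, Schlag and Voda \cite{DGSV} proved homogeneity of the spectrum. For recent work on Cantor spectrum, and on which gaps are open, see \cite{GJY,LXZ,LWWZ}. To our knowledge, exponential decay in the label has not been established for general analytic potentials in this regime, even at large coupling and Diophantine frequency.

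We prove it here, for all accelerations and with Liouville frequencies allowed. For $E\in\Sigma$, define the local decay rate
\[
\gamma(E)=\inf\ \liminf_{i\to\infty}\frac{-\ln|G_{m_i}|}{|m_i|}.
\]
The infimum is over all sequences of distinct gaps $G_{m_i}$ converging to $E$, and $\inf\emptyset=\infty$. Thus, if $\gamma_0<\gamma(E)$, then $|G_m|\le e^{-\gamma_0|m|}$ for all gaps close to $E$ with $|m|$ large.

\begin{thm}\label{main1}
Let $f$ be real analytic, $\beta=\beta(\alpha)<\infty$ and $E\in\Sigma$. If $L(E)>2\omega(E)\beta$, then
\[
\gamma(E)\ge\frac{\big(L(E)-2\omega(E)\beta\big)^2}{60\,\omega(E)^2L(E)}>0 .
\]
\end{thm}

When $\beta(\alpha)=0$, we can identify the best constant.

\begin{thm}\label{main2}
Let $f$ be real analytic, $\beta(\alpha)=0$, $E\in\Sigma$ and $L(E)>0$. Then
\[
\gamma(E)\ge\frac{L(E)}{\omega(E)^2}.
\]
\end{thm}

\begin{thm}\label{main3}
Let $\alpha$ be Diophantine, let $\omega\ge1$ be an integer and let $\epsilon>0$. There is a nonempty open set of real trigonometric polynomials of degree $\omega$ in which a Baire generic $f$ has an energy $E\in\Sigma$ with
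\[
L(E)>0,\qquad \omega(E)=\omega,\qquad \gamma(E)\le(1+\epsilon)\frac{L(E)}{\omega^2}.
\]
\end{thm}

\begin{rem}
(1) For $f=2\lambda\cos2\pi x$ with $|\lambda|>1$, Theorem \ref{main2} gives the rate $\ln|\lambda|$ of \cite{GYZ}.

(2) The potential $2\lambda\cos2\pi\omega x$ has rate $L/\omega$ at Diophantine frequencies, and one might expect that bound in general. By Theorem \ref{main3}, it fails for every $\omega\ge2$.

(3) If $f$ is a trigonometric polynomial of degree $n$, then $\omega(E)\le n$ by convexity, and $L(E)\ge\ln|\widehat f_n|$ by \cite{Herman}. Hence Theorem \ref{main1} covers the whole spectr um as soon as $\ln|\widehat f_n|>2n\beta(\alpha)$.

(4) In view of \cite{ALSZ}, some restriction on $\beta(\alpha)$ is to be expected. We do not prove that the restriction in Theorem \ref{main1} is optimal, and we do not determine the best rate when $\beta(\alpha)>0$.
\end{rem}

There are two applications to the whole spectrum. The first is the strong coupling counterpart of the theorem of Liu and Shi.

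\begin{thm}\label{main4}
For each nonconstant real analytic $f$ there is $C=C(f)$ with the following property. If $\ln|\lambda|\ge C(1+\beta(\alpha))$, then all but finitely many gaps of $H_{\lambda f,\alpha,x}$ satisfy $|G_m|\le|\lambda|^{-|m|/C}$.
\end{thm}

The second combines our result with \cite{LYZZ}, and has no condition on the size of $f$. The word typical has the measure-theoretic meaning of \cite{Global,LYZZ}.

\begin{thm}\label{main5}
Let $\beta(\alpha)=0$. For typical real analytic $f$ there are $C,c>0$ such that every gap satisfies $|G_m|\le Ce^{-c|m|}$.
\end{thm}

Let us describe the method, which uses neither reducibility nor duality. The label $m$ is the winding number of a matrix element of the $n$-step transfer matrix, once $n$ is so large that hyperbolicity is visible at every phase. We show that this happens for $n=O(\ln|G_m|^{-1})$. Convexity then gives $|m|\le(\omega+o(1))n$, and Theorem \ref{main1} follows.

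The square in Theorem \ref{main2} has the following origin. The label is a sum of spectral flows along orbits of the rotation. An orbit segment carries at most $2\omega$ resonances, and each changes the flow by at most one. A nonzero flow cannot travel farther than $k\approx L^{-1}\ln|G_m|^{-1}$ without meeting a resonance. The extreme profile is therefore
\[
1,\,2,\,\dots,\,\omega,\,\dots,\,2,\,1,
\]
with each value held for time $k$. Its sum is $\omega^2k$. Theorem \ref{main3} is proved by realizing this profile.

Several tools come from earlier work. Our large deviation estimate follows the scheme of Bourgain and Goldstein \cite{BG}; see \cite{HZ} for Liouville frequencies. That the acceleration counts zeros of finite volume determinants is due to Han and Schlag \cite{HS}. Additivity of such counts goes back to Goldstein and Schlag \cite{GS08}. In the construction we prescribe spectral data and solve for the potential, in the spirit of \cite{Craig,Poschel}, and open the gap by resonances, as in \cite{Sinai,GS11}.

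Section 2 collects preliminaries. Sections 3 and 4 bound the label of a gap in terms of its length, and Section 5 constructs large gaps. The main theorems are deduced in Section 6. A fixed point lemma is proved in the Appendix.

\section{Basic concepts and notations}

\subsection{Lyapunov exponent and acceleration}
Put
\[
A(z)=\begin{pmatrix}E-f(z)&-1\\1&0\end{pmatrix},\qquad A_n(z)=A(z+(n-1)\alpha)\cdots A(z),
\]
\[
L(E,y)=\lim_{n\to\infty}\frac1n\int_0^1\ln\|A_n(x+iy)\|\,dx,\qquad L(E)=L(E,0).
\]
By \cite{Global}, $L(E,\cdot)$ is even, convex and piecewise affine with slopes in $2\pi\Z$. Its right derivative at $0$ is $2\pi\omega(E)$. The function $\omega(E)$ is upper semicontinuous, and $\omega(E)\ge1$ at supercritical energies. By \cite{BJ}, $L(E)$ is continuous.

In Sections 2--4 we fix a supercritical $E_0\in\Sigma$ and write $L=L(E_0)$, $\omega=\omega(E_0)$, $\beta=\beta(\alpha)<\infty$. Choose $y_0>0$ such that $L(E_0,y)=L+2\pi\omega|y|$ for $|y|\le y_0$. For every $\varepsilon>0$ and all $E$ close enough to $E_0$,
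\begin{gather}
\ln\|A_n(x+iy)\|\le n(L+2\pi\omega|y|+\varepsilon)+C_\varepsilon,\label{up}\\
\int_0^1\ln\|A_n(x+iy)\|\,dx\ge nL(E)\ge n(L-\varepsilon),\label{low}
\end{gather}
for all $n\ge0$ and $|y|\le y_0$. Here \eqref{up} follows from the uniform subadditive ergodic theorem \cite{Furman} and compactness in $y$.

\subsection{The invariant directions in a gap}
Let $E\in G_m$. The cocycle is uniformly hyperbolic \cite{Johnson}. Let $u(x)$ and $s(x)$ be unit vectors, continuous in $x\in\R$, which span the unstable and the stable direction. By the gap labelling, these directions have degree $\pm m$ as maps $\R/\Z\to\R/\pi\Z$. The two degrees are equal, since the directions never meet.

\begin{lem}\label{gap}
Let $d=\dist(E,\Sigma)$. For $x,x'\in\R$ and $n\ge1$,
\begin{gather*}
\|A_n(x)u(x)\|\ge d/2,\qquad \|A_n(x)s(x)\|\le2/d,\\
|\det(u(x),s(x))|\ge cd,\qquad |\det(u(x),u(x'))|\le Cd^{-2}|x-x'|,
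\end{gather*}
where $c,C>0$ depend only on $f$.
\end{lem}

\begin{proof}
Let $\phi^\pm$ be solutions decaying at $\pm\infty$, with Wronskian $W$. The Green function has modulus $|\phi^-_i\phi^+_j/W|$ for $i\le j$, and the resolvent has norm $1/d$. Normalize $(\phi^-_0,\phi^-_{-1})=u(x)$ and $(\phi^+_n,\phi^+_{n-1})=s(x+n\alpha)$. Taking $i\in\{-1,0\}$ and $j\in\{n-1,n\}$ gives
\[
|\det(A_n(x)u(x),s(x+n\alpha))|=|W|\ge d/2 .
\]
This implies the first bound. Since $|\det(u,s)|=|W|\,\|A_ns\|$, it also implies the second bound and, for $n=1$, the third.

Now normalize $(\phi^+_0,\phi^+_{-1})=s(x)$. Then $|W|\le1$, and one column of the resolvent gives $\sum_{j<0}|\phi^-_j|^2\le2d^{-2}$. The last bound follows from Green's identity
\[
|\det(u(x),u(x'))|=\Big|\sum_{j<0}\big(f(x+j\alpha)-f(x'+j\alpha)\big)\phi^-_j(x)\phi^-_j(x')\Big|.\qedhere
\]
\end{proof}

\subsection{Subharmonic functions}
Let $w$ be $1$-periodic and subharmonic near $\{|\Im z|\le y_0\}$, with $w\le Cn$ and $\sup_\R w\ge0$. Let $0<y_1\le y_0/2$, and let $\mu$ be the Riesz measure of $w$ restricted to one period of $\{|\Im z|<y_1\}$. The Riesz representation \cite[Lemma 2.2]{GS08} says that
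\begin{equation}\label{riesz}
w(z)=\int\ln|e^{2\pi iz}-e^{2\pi i\zeta}|\,d\mu(\zeta)+w_0(z),
\end{equation}
where $\|\mu\|\le C'n$, $w_0$ is harmonic, and $|w_0|+|\nabla w_0|\le C'n$ for $|\Im z|\le y_1/2$. The constant $C'$ depends only on $C,y_0,y_1$. In particular, $w$ has $L^2$ norm $O(n)$ on each line $\Im z=y$ with $|y|\le y_0/4$.

The mean $J(y)=\int_0^1w(x+iy)\,dx$ is convex, and $J''/2\pi$ is the projection of the Riesz measure to the $y$-axis. So if $J$ is even,
\begin{equation}\label{mass}
\|\mu\|\le\frac{J(y_0)-J(0)}{\pi(y_0-y_1)}.
\end{equation}

\subsection{Conventions}
In Sections 3 and 4, $G_m$ runs through a sequence of distinct gaps converging to $E_0$, and $E$ is the midpoint of $G_m$. We put
\[
d=|G_m|/2,\qquad t=\ln(1/d)\to\infty .
\]
The symbol $o(1)$ refers to this limit, and $t$ is always assumed large. The Lebesgue measure of a set $X$ is $|X|$.

\section{The label as a winding number}

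The main result of this section is the following.

\begin{thm}\label{wind}
If $L'=L-2\omega\beta>0$, then $|m|\le(60+o(1))\,\omega^2L\,t/L'^2$.
\end{thm}

We need two lemmas. The first is a variant of an estimate in \cite[Section 9]{AJ}.

\begin{lem}\label{logsum}
Let $\varepsilon>0$. If $R$ is large and $I$ is a set of $R$ consecutive integers, then for all $x\in\R$ and $\varrho\in[0,1]$,
\[
\sum_{j\in I}\ln|1-\varrho e^{2\pi i(x+j\alpha)}|\ge-(\beta+\varepsilon)R+\ln\min_{j\in I}\|x+j\alpha\|.
\]
\end{lem}

\begin{proof}
The function $g(x)=\ln|1-\varrho e^{2\pi ix}|$ has mean zero, and $g(x)\ge\ln\|x\|$. For small $\delta>0$, put $\varphi(\sigma)=\mathbf 1_{\sigma\le\delta}\ln(1/\sigma)$. Then
\[
g(x)\ge\max(g(x),\ln\delta)-\varphi(\|x\|).
\]
The first term is Lipschitz, uniformly in $\varrho$, and has nonnegative mean. Its sum over $I$ is therefore at least $-\varepsilon R/3$ for large $R$.

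Let $q\le R<q'$ be consecutive denominators of convergents of $\alpha$. Divide $I$ into $\lceil R/q\rceil$ blocks of length at most $q$. The points $x+j\alpha$ of one block are $1/(2q)$-separated. Apart from the one closest to $0$, they contribute at most $8q\int\varphi$ to the sum of $\varphi$. Over all blocks this is at most $16R\int\varphi\le\varepsilon R/3$, if $\delta$ is small.

The remaining $\lceil R/q\rceil$ points are $1/(2q')$-separated. Apart from the one closest to $0$, they contribute at most $(R/q)\ln(4q')\le(\beta+\varepsilon/3)R$.
\end{proof}

\begin{lem}\label{ldt}
Let $0<\sigma\le L$. For $E$ close to $E_0$, $n$ large and $|y|\le1/n$,
\[
\big|\{x\in\R/\Z:\ \ln\|A_n(x+iy)\|<(L-2\omega\beta-\sigma)n\}\big|\le\exp\Big(-\frac{\sigma^2n}{5\omega L}\Big).
\]
\end{lem}

\begin{proof}
Let $w=\ln\|A_n\|$ and fix a small $\varepsilon>0$. By \eqref{up}, \eqref{low} and \eqref{mass}, we may take $y_1$ so small, and then $E$ so close to $E_0$, that $\|\mu\|\le(2\omega+\varepsilon)n$ for large $n$.

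Let $I$ be an interval of $R=\sigma n/L+O(1)$ integers centered at $0$, and let $z=x+iy$. The cocycle identity and \eqref{up} give
\[
w(z+j\alpha)\le w(z)+2(L+\varepsilon)|j|+C_\varepsilon',\qquad j\in I.
\]
Average this over $j\in I$ and insert \eqref{riesz}. The average of $w_0$ differs from its mean by $o(n)$. The kernel, minus its mean in $x$, has the form considered in Lemma \ref{logsum}. Using \eqref{low}, we obtain
\[
w(z)\ge n\Big(L-2\omega\beta-\frac\sigma2-C\varepsilon\Big)-\frac{(2\omega+\varepsilon)n}{R}\,p(x),
\]
where $C$ does not depend on $\varepsilon$ and
\[
p(x)=\frac1{(2\omega+\varepsilon)n}\int\ln\frac1{\min_{j\in I}\|x+j\alpha-\Re\zeta\|}\,d\mu(\zeta).
\]
By Jensen's inequality, $\int_0^1e^{0.9p}\,dx\le CR$. On the set in the statement, $p\ge0.24\,\sigma^2n/(\omega L)$ if $\varepsilon$ is small enough. Chebyshev's inequality finishes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{wind}]
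Take $\sigma=L'/2$ and $n=\lceil60\omega Lt/L'^2\rceil$. By Lemma \ref{ldt}, every real $x$ lies within $d^3$ of a point $x'$ with
\[
\|A_n(x')\|\ge e^{L'n/2}\ge d^{-30}.
\]
Let $u^*,s^*$ be the basis dual to $u,s$. Both vectors have norm $|\det(u,s)|^{-1}$, and
\begin{equation}\label{split}
A_n=(A_nu)\,u^{*T}+(A_ns)\,s^{*T}.
\end{equation}
Hence $\|A_n(x')u(x')\|\ge d^{-28}$ by Lemma \ref{gap}. The function $\ln\|A_nu\|$ is a Birkhoff sum of $\ln\|Au\|$, so its Lipschitz constant is at most $Cnd^{-2}$. Therefore
\[
\|A_n(x)u(x)\|\ge d^{-27}\ge2\|A_n(x)s(x)\|\qquad\text{for all }x\in\R.
\]

Consider the holomorphic function $b(z)=(1,i)A_n(z)(1,i)^T$. On $\R$, the contribution to $b$ of the first term in \eqref{split} has modulus $\|A_nu\|\,\|u^*\|$. This is at least twice that of the second term. Its argument is the sum of the angles of $A_nu$ and $u^*$. The first vector is parallel to $u(x+n\alpha)$ and the second is perpendicular to $s(x)$. So $b$ has winding number $\pm m$. Moreover,
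\[
\int_0^1\ln|b|\,dx\ge\int_0^1\ln\|A_nu\|\,dx-\ln2=nL(E)-\ln2 .
\]
The convex function $J(y)=\int_0^1\ln|b(x+iy)|\,dx$ has $|J'(0)|=2\pi|m|$. Thus \eqref{up} yields
\[
2\pi|m|y_0\le\max_\pm J(\pm y_0)-J(0)\le(2\pi\omega y_0+o(1))\,n.\qedhere
\]
\end{proof}

\section{Counting zeros along an orbit}

Throughout this section $\beta=0$. Our goal is the following bound.

\begin{thm}\label{count}
We have $|m|\le(\omega^2/L+o(1))\,t$.
\end{thm}

Fix a small $\eta>0$ and put
\[
\ell=\lfloor\eta t\rfloor,\qquad k=\Big\lceil\frac{t+1}{L-4\eta}\Big\rceil,\qquad N=\lfloor t/\eta\rfloor .
\]
For real unit vectors $\xi,\xi'$, let $F_n(z)=\det(A_n(z)\xi,\xi')$. Define the exceptional sets, in one period,
\begin{align*}
\mathcal B&=\{z:\ |\Im z|\le1/N,\ \ |F_n(z)|<e^{(L-\eta)n}\text{ for some }\ell\le n\le N\},\\
\mathcal B_\R&=(\mathcal B\cap\R)\cup\{x:\ |\det(u(x),\xi')|\le e^{-L\ell/2}\}.
\end{align*}
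For any nonzero complex matrix $B$, the pairs $(\xi,\xi')$ with $|\det(B\xi,\xi')|\le\delta\|B\|$ have measure at most $C\delta^{1/2}$. So Lemma \ref{ldt} with $\sigma=\eta/2$, together with Fubini's theorem, lets us choose $\xi,\xi'$ such that
\begin{equation}\label{bad}
\operatorname{area}(\mathcal B)\le e^{-ct},\qquad|\mathcal B_\R|\le e^{-ct}.
\end{equation}
The vectors depend on the gap. The constant $c\in(0,L\eta)$ does not, and it is fixed for the rest of this section.

Let $r=1/\lceil e^{ct/10}\rceil$ and $r_1=r/N^4$. For $\ell\le n\le N$, \eqref{bad} and the $L^2$ bound of Section 2.3 give $\int_0^1\ln|F_n|\,dx\ge(L-\eta)n-1$. By \eqref{up} and \eqref{mass}, the number $Z_n$ of zeros of $F_n$ with $|\Im z|\le3r$ satisfies
\begin{equation}\label{Zn}
Z_n\le(2\omega+C_0\eta)n\le(2\omega+\tfrac14)n,
\end{equation}
where $C_0$ is independent of $\eta$. Zeros are counted with multiplicity. Let $\mathcal Z$ be the set of all these zeros for $\ell\le n\le N$. It has at most $3\omega N^2$ elements.

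Choose $r'\in[r,2r]$ such that the lines $\Im z=\pm r'$ are at distance at least $r_1$ from $\mathcal Z$. Next consider the points $x$ such that, for some $|j|\le5N$, the point $x+j\alpha$ lies in $\mathcal B_\R$ or within $r_1$ of $\Re\mathcal Z$. They form a set of measure less than $r$. So some grid $x_0+r\Z$ avoids them. This grid divides one period of the strip $|\Im z|\le r'$ into \emph{cells}
\[
Q=[x,x+r]+i[-r',r'].
\]

Let $\widetilde u(x)$ be a continuous angle of $u(x)$, and let $\theta,\theta'$ be angles of $\xi,\xi'$. Put $\nu(x)=\lfloor(\widetilde u(x)-\theta')/\pi\rfloor$. For a cell $Q$ and integers $a,b\in[-2N,2N]$ with $\ell\le b-a\le N$, define
\[
Z(a,b)=\#\{\text{zeros of }F_{b-a}\text{ in }Q+a\alpha\},\qquad h_b=\nu(x+r+b\alpha)-\nu(x+b\alpha).
\]
The number $h_b$ is the flow mentioned in the introduction. Summing over the cells gives
\begin{equation}\label{cells}
\sum_Qh_b=\pm m,\qquad\sum_QZ(a,b)\le Z_{b-a}.
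\end{equation}
Since $\beta=0$, the translates $Q+a\alpha$ of a single cell are disjoint. Hence we also have
\begin{equation}\label{orbit}
\sum_aZ(a,a+n)\le Z_n\qquad\text{for each }Q.
\end{equation}

\begin{lem}\label{key}
For each cell there are integers $R_b,R'_a,h'_a$ such that, in the above range of indices,
\begin{enumerate}
\item[(i)] $Z(a,b)=R_b-R'_a$;
\item[(ii)] $|h_b-h'_a|\le Z(a,b)$;
\item[(iii)] if $Z(b-k,b)=0$, then $h_b=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i). The function $F_{a,b}(z)=F_{b-a}(z+a\alpha)$ is the Wronskian of the solution with data $\xi$ at time $a$ and the solution with data $\xi'$ at time $b$. By the Pl\"ucker identity,
\[
F_{a-1,b+1}F_{a,b}-F_{a-1,b}F_{a,b+1}
\]
is, up to sign, a product of the form $\det(A(\cdot)\xi,\xi)\det(A(\cdot)\xi',\xi')$. So it is bounded by a constant. It follows that
\[
g=\ln|F_{a-1,b+1}F_{a,b}|-\ln|F_{a-1,b}F_{a,b+1}|
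\]
satisfies $|g|\le e^{-L\ell}$ in $|\Im z|\le1/N$, outside two translates of $\mathcal B$. Its $L^2$ norm is $O(N)$, so its $L^1$ norm on this strip is at most $CNe^{-ct/2}$.

Take a cutoff $\chi$ which equals $1$ on $Q$, is supported within $r_1/2$ of $Q$, and has $|\Delta\chi|\le Cr_1^{-2}$. By the choice of the cells,
\[
Z(a-1,b+1)+Z(a,b)-Z(a-1,b)-Z(a,b+1)=\frac1{2\pi}\int g\,\Delta\chi=o(1).
\]
The left side is an integer, so it vanishes. Thus $Z(a,b+1)-Z(a,b)$ is independent of $a$. This is (i).

(ii). Let $\widetilde A(x):\R\to\R$ be a continuous lift of the action of $A(x)$ on angles. It is uniformly Lipschitz and commutes with translation by $\pi$. There is an integer $p$ with $\widetilde A(x)\widetilde u(x)=\widetilde u(x+\alpha)+\pi p$. Let $\widetilde A_n$ denote the iterates, and put
\[
\nu_n(x)=\lfloor(\widetilde A_n(x)\theta-\theta')/\pi\rfloor .
\]

Suppose that $x-n\alpha\notin\mathcal B_\R$ for $\ell\le n\le N$. The vectors $v_n=A_n(x-n\alpha)\xi$ then satisfy
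\[
\|v_n\|\ge e^{(L-\eta)n},\qquad|\det(v_{n+1},v_n)|\le C,\qquad|\det(v_N,u(x))|\le2/d,
\]
the last bound by Lemma \ref{gap}. Summing the angles, we see that every line $\R v_n$ is within $e^{-L\ell}$ of $\R u(x)$.

Now let $x$ be a grid point translated by $a\alpha$. By the previous paragraph there are integers $j_n$ with
\[
|\widetilde A_n(x)\theta-\widetilde u(x+n\alpha)-\pi j_n|\le e^{-L\ell},\qquad\ell\le n\le N.
\]
Applying $\widetilde A(x+n\alpha)$ shows that $j_{n+1}=j_n+p$. Since $x+n\alpha\notin\mathcal B_\R$, we conclude that
\[
\nu_n(x)=\nu(x+n\alpha)+np+j(x),
\]
with $j(x)$ independent of $n$. So the increment of $\nu_{b-a}$ across $(Q+a\alpha)\cap\R$ has the form $h_b-h'_a$. Its modulus is at most the number of real zeros of $F_{b-a}$ in that interval.

(iii). Suppose $h_b\ne0$. Then there is a real $x\in Q+(b-k)\alpha$ with $u(x+k\alpha)=\pm\xi'$. By Lemma \ref{gap},
\[
|F_k(x)|=\frac{|\det(\xi,u(x))|}{\|A_k(x)u(x)\|}\le\frac2d .
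\]
If $Z(b-k,b)=0$, then $\ln|F_k|$ is harmonic in the disc $D(x,r_1)$. By \eqref{up} it is at most $(L+o(1))k$ there. By \eqref{bad} it is at least $(L-\eta)k$ at some point of $D(x,r_1/2)$. Harnack's inequality gives $\ln|F_k(x)|\ge(L-4\eta)k\ge t+1$, a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{count}]
Put $T=\lfloor N/(8\omega)\rfloor$, $k'=k+6\omega\ell$ and $T'=(2\omega+2)k'$. For small $\eta$ we have $2T'<T$.

Fix a cell. Call $b\in[-N,2N]$ \emph{quiet} if $Z(b-\ell,b)=0$. By \eqref{Zn} and \eqref{orbit}, at most $3\omega\ell$ times are not quiet. If $a$ is quiet, then $R'_{a-\ell}=R_a$ and $h'_{a-\ell}=h_a$. So Lemma \ref{key} gives
\begin{equation}\label{lip}
|h_b-h_a|\le R_b-R_a=Z(a-\ell,b)\qquad(a\text{ quiet},\ a\le b\le a+N-\ell).
\end{equation}
In particular $R$ is nondecreasing along the quiet times of $[0,T]$. Let $a_0$ and $b_0$ be the first and the last of these times, and put $\varrho=R_{b_0}-R_{a_0}$. We claim that
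\begin{equation}\label{rho}
\varrho\le2\omega,\qquad\varrho\le Z(-\ell,T).
\end{equation}
The second bound holds because $R_{b_0}\le R_T$ and $R_{a_0}\ge R'_{-\ell}$. For the first, take any quiet $a\in[T-N+\ell,0]$. By \eqref{lip},
\[
Z(a-\ell,a-\ell+N)=R_{a-\ell+N}-R_a\ge\varrho .
\]
There are at least $N-T-4\omega\ell$ such $a$. Thus $\varrho(N-T-4\omega\ell)\le(2\omega+\frac14)N$ by \eqref{orbit}. For small $\eta$ this forces $\varrho<2\omega+1$, and \eqref{rho} follows.

Call a level set of $R$ among the quiet times of $[0,T]$ a \emph{plateau}. There are at most $2\omega+1$ plateaus, and $h$ is constant on each by \eqref{lip}. Suppose a plateau has more than $k'$ elements. Then more than $6\omega\ell$ pairs $(b-k+\ell,b)$ lie between its ends, so one such pair consists of quiet times. For that pair $Z(b-k,b)=0$. By Lemma \ref{key}(iii), $h=0$ on the plateau. It follows that each of $[0,T']$ and $[T-T',T]$ contains a quiet time at which $h=0$.

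Let $I=[T',T-T']\cap\Z$. For quiet $j\in I$, \eqref{lip} now gives
\[
|h_j|\le\min(R_j-R_{a_0},\,R_{b_0}-R_j).
\]
Each plateau with $h\ne0$ has at most $k'$ elements. Therefore, by \eqref{rho},
\begin{equation}\label{tent}
\sum_{j\in I\text{ quiet}}|h_j|\le k'\sum_{i=0}^{\varrho}\min(i,\varrho-i)\le\frac{k'\varrho^2}4\le\frac{k'\omega}2\,Z(-\ell,T).
\end{equation}

Suppose $j\in I$ is not quiet. Then $R_j=R'_{j-\ell}+Z(j-\ell,j)\le R_{b_0}+Z(j-\ell,j)$. Using \eqref{lip} with a quiet $a\in[0,T']$ at which $h_a=0$, we get
\begin{equation}\label{loud}
|h_j|\le2\omega+Z(j-\ell,j)\le3\omega Z(j-\ell,j).
\end{equation}

Finally, sum \eqref{tent} and \eqref{loud} over the cells and over $j\in I$. By \eqref{Zn} and \eqref{cells},
\[
|m|\le\frac{k'\omega}2\,(2\omega+C_0\eta)\,\frac{T+\ell}{T-2T'}+9\omega^2\ell .
\]
Divide by $t$, let $t\to\infty$, and then let $\eta\to0$.
\end{proof}

\section{The construction of large gaps}

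In this section $\omega$ is any positive integer and $0<\eta<1/(20\omega)$. The frequency satisfies $\|l\alpha\|\ge\kappa_0|l|^{-\tau}$ for $l\ne0$, with $\tau\ge2$. For $a\in\R^{2\omega}$, put
\[
v_a(x)=\prod_{j=1}^{2\omega}2\sin\pi(x-a_j).
\]
This is a real trigonometric polynomial of degree $\omega$ whose top Fourier coefficient has modulus $1$.

Fix $a^0$ such that the $a^0_j$ are distinct modulo $1$ and the slopes $v'_{a^0}(a^0_j)$ are distinct. A generic $a^0$ will do. Indeed, for $\omega=1$ the two slopes are opposite. For $\omega\ge2$ the difference of two slopes is analytic in $a$, and it is nonzero when exactly one of the two zeros is double. Number the zeros so that the sign $\sigma_j$ of the slope is $+1$ for $j\le\omega$ and $-1$ for $j>\omega$. Fix a small $\rho>0$, depending only on $a^0$. We use the maximum norm on $\R^{2\omega}$.

\begin{thm}\label{constr}
There is $\lambda_0>1$ such that the following holds for $\lambda>\lambda_0$ and $|a-a^0|<\rho/4$. There are real trigonometric polynomials $f_k$ of degree $\omega$ with $f_k\to\lambda v_a$ such that, for large $k$, the operator $H_{f_k,\alpha,x}$ has a gap $G_m$ with
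\[
|m|\ge\omega^2k,\qquad|G_m|\ge\lambda^{-(1+8\omega\eta)k}.
\]
\end{thm}

Put $\varepsilon=1/\lambda$, $\mu=\varepsilon^{1-\eta}$ and $\vartheta=\varepsilon^{\eta/2}$. We work with the rescaled operators $H_v(x)=\varepsilon H_{\lambda v,\alpha,x}$. Let $B=3\tau^3$, and let $\kappa\in(0,\kappa_0/2)$ be a small constant, fixed in Step 1 below. Call $c\in\R^{2\omega}$ \emph{$k$-nonresonant} if
\[
\|c_j+l\alpha-c_i\|\ge\kappa|l|^{-B}\qquad\text{for all }i,j\text{ and }0<|l|<k .
\]
Constants $C$ do not depend on $\varepsilon$ or $k$. The next lemma is proved in the Appendix.

\begin{lem}\label{fixed}
Let $\varepsilon$ be small. To each $c$ with $|c-a^0|\le\rho$ one can assign $\mathfrak a(c)\in\R^{2\omega}$ and real sequences $\psi_1,\dots,\psi_{2\omega}$ with the following properties.
\begin{enumerate}
\item[(i)] The map $c\mapsto\mathfrak a(c)-c$ has size and Lipschitz constant at most $C\vartheta$.
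\item[(ii)] We have $\psi_j(0)=1$, and $|\psi_j(l)|\le\vartheta\mu^{|l|}|l|^{-2B}$ for $l\ne0$.
\item[(iii)] If $c$ is $k$-nonresonant, then $\mathcal E_j=H_{v_{\mathfrak a(c)}}(c_j)\psi_j$ satisfies
\[
|\mathcal E_j(l)|\le\mu^{k+||l|-k|}\qquad\text{for all }l.
\]
\end{enumerate}
\end{lem}

\begin{proof}[\bf Proof of Theorem \ref{constr}]
We fix a small $\varepsilon$ and let $k\to\infty$.

\emph{Step 1. A chain of resonances.}
For $|E|\le\rho/C$ we have $v_a-E=v_{a(E)}$, where $|a(E)-a^0|<\rho/2$ and $a_j'(E)=1/v_a'(a_j(E))$. By Lemma \ref{fixed}(i), we can write $a(E)=\mathfrak a(c(E))$, and $c(E)-a(E)$ is $C\vartheta$-Lipschitz. The slopes are distinct. So for $i\ne j$ and small $\varepsilon$, the function $c_i(E)-c_j(E)$ is bi-Lipschitz, with constants independent of $\kappa$ and $\varepsilon$. Hence, outside a set of $E$ of measure $O(\kappa)$,
\begin{equation}\label{nr}
\|c_j(E)+l\alpha-c_i(E)\|\ge2\kappa|l|^{-\tau}\qquad\text{for all }i,j\text{ and }l\ne0 .
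\end{equation}
Fix $\kappa$ so small that such an $E$ exists, and fix this $E$.

Any $n$ consecutive multiples of $\alpha$ are $Cn^{-1/\tau}$-dense in $\R/\Z$. So there are a point $c$ and integers $0=n_1<\dots<n_{2\omega}$ with
\[
|c-c(E)|\le Ck^{-1/\tau},\qquad k\le n_{j+1}-n_j\le(1+\eta)k,\qquad c_j\equiv c_1+n_j\alpha\bmod1 .
\]
This $c$ is $k$-nonresonant. For $|l|\le k^{1/(2\tau^2)}$, this follows from \eqref{nr}. For the remaining $|l|<k$, we have $\|(n_j-n_i+l)\alpha\|\ge k^{-\tau}/C\ge\kappa|l|^{-B}$.

Put $v=v_{\mathfrak a(c)}$. Then $v\to v_a-E$ as $k\to\infty$.

\emph{Step 2. The couplings.}
Let $H=H_v(c_1)$, $\phi_j=\psi_j(\cdot-n_j)$ and $J_{ij}=\langle\phi_i,H\phi_j\rangle$. We claim that
\begin{equation}\label{J}
|J_{ij}|\le C\mu^k,\qquad|J_{ij}|\le Ck\mu^{2k}\ \text{ if }|i-j|\ge2,\qquad|J_{i,i+1}|\ge\varepsilon^{(1+2\eta)k}.
\end{equation}
The first two bounds follow from Lemma \ref{fixed}. For the third, write $W_n(\phi,\chi)=\phi(n)\chi(n+1)-\phi(n+1)\chi(n)$, so that
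\begin{equation}\label{green}
\varepsilon(W_n-W_{n-1})=\phi(n)(H\chi)(n)-\chi(n)(H\phi)(n).
\end{equation}
Take $\phi=\phi_i$, $\chi=\phi_{i+1}$ and $p=\lfloor(n_i+n_{i+1})/2\rfloor$. Summing \eqref{green} over $n>p$ and using Lemma \ref{fixed}, we get
\[
J_{i,i+1}=\varepsilon W_p(\phi,\chi)+\sum_{n>p}\phi\,H\chi+\sum_{n\le p}\chi\,H\phi=\varepsilon W_p(\phi,\chi)+O(\mu^{2k}).
\]

Let $\zeta,\zeta'$ be the formal solutions of $H\zeta=H\zeta'=0$ with
\[
\zeta(n_i)=\zeta'(n_{i+1})=0,\qquad\zeta(n_i+1)=\zeta'(n_{i+1}-1)=1 .
\]
They grow by at most a factor $C/\varepsilon$ per step, while $|H\phi|,|H\chi|\le\mu^k$. Sum \eqref{green} from $n_i$ to $p$ for the pairs containing $\zeta$, and from $p$ to $n_{i+1}$ for those containing $\zeta'$. This gives
\[
|W_p(\phi,\zeta)|,\,|W_p(\chi,\zeta')|\to1,\qquad W_p(\chi,\zeta),\,W_p(\phi,\zeta')\to0 .
\]
By the Pl\"ucker identity, $|W_p(\phi,\chi)W_p(\zeta,\zeta')|\to1$. Since $|W_p(\zeta,\zeta')|=|\zeta(n_{i+1})|\le(C/\varepsilon)^{(1+\eta)k}$, the claim follows.

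\emph{Step 3. A finite matrix.}
Put $M=\varepsilon^{(1-2\eta)k}$, so that $\mu^k=o(M)$. The number $b_j=\sum_lv'(c_j+l\alpha)\psi_j(l)^2$ has sign $\sigma_j$ and modulus between $1/C$ and $C$. Let $\iota(i)=\iota(i+\omega)=i$ for $1\le i\le\omega$. For $y\in[-M/10,M/10]^{2\omega}$, let $Y(\delta)$ be the symmetric tridiagonal matrix with
\[
Y_{jj}=b_j(\delta+\iota(j)M+y_j),\qquad Y_{j,j+1}=J_{j,j+1}.
\]
We claim that $y$ can be chosen so that
\begin{equation}\label{Y}
\|Y(\delta)^{-1}\|\le\frac{\Lambda}{|\delta|+M}\quad\text{for all }\delta\in\R,\qquad\text{where }\Lambda=C\varepsilon^{-8\omega\eta k}.
\end{equation}

If $|\delta+iM|>M/2$ for all $1\le i\le\omega$, the diagonal dominates and \eqref{Y} holds. Suppose $|\delta+iM|\le M/2$. Then $|Y_{jj}|\ge M/C$ whenever $\iota(j)\ne i$. The Schur complement on the pair $\{i,i+\omega\}$ has diagonal entries
\[
b_j\big(\delta+iM+y_j-p_j(\delta,y)\big),\qquad p_j=o(M),\quad\partial_\delta p_j=o(1).
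\]
Its off-diagonal entry is $\pm J_{i,i+1}\cdots J_{i+\omega-1,i+\omega}$ divided by the determinant of the block strictly between $i$ and $i+\omega$. By \eqref{J}, its modulus is at least $M\varepsilon^{4\omega\eta k}/C$.

By Brouwer's theorem, choose $y$ with $y_j=p_j(-\iota(j)M,y)$ for all $j$. Then both diagonal entries of the Schur complement vanish at $\delta=-iM$. They are monotone in opposite directions, so their product is never positive. Hence $|\det Y(\delta)|\ge M^{2\omega}\varepsilon^{8\omega\eta k}/C$. As $\|Y(\delta)\|\le CM$, this proves \eqref{Y}.

Now choose a real trigonometric polynomial $w$ of degree at most $\omega$ with
\[
\sum_lw(c_j+l\alpha)\psi_j(l)^2=Y_{jj}(0)-J_{jj}\quad\text{for all }j,\qquad\|w\|_{C^1}\le CM .
\]
This is possible because the left side is a small perturbation of evaluation at $2\omega$ separated points. Put $r=M^{1/2}$. For $|\delta|\le r$, Taylor's formula, \eqref{J} and Lemma \ref{fixed}(ii) give
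\begin{equation}\label{block}
\langle\phi_i,H_{v+w}(c_1+\delta)\phi_j\rangle=Y_{ij}(\delta)+O\big(r(|\delta|+M)\big).
\end{equation}
Since $\Lambda r\to0$, this matrix also satisfies \eqref{Y}, with $2\Lambda$ in place of $\Lambda$.

\emph{Step 4. The gap.}
For $x\in\R$ we define an operator $\Psi$ and a diagonal operator $D$. If $\|x+n\alpha-c_j\|\le\rho$ for some $j$, then the $n$th column of $\Psi$ is $\psi_j(\cdot-n)$, and $D_n=v(x+n\alpha)-v(c_j)$. Otherwise the column is the $n$th basis vector, and $D_n=v(x+n\alpha)$. Thus $D_n$ has the sign of $v_c(x+n\alpha)$, and $|D_n|$ is comparable to $\min_j\|x+n\alpha-c_j\|$.

We have
\[
H_v(c_j+\delta)\psi_j=\mathcal E_j+\big(v(c_j+\delta+\cdot\,\alpha)-v(c_j+\cdot\,\alpha)\big)\psi_j .
\]
So Lemma \ref{fixed} and the Schur test give $\|\Psi-I\|\le\frac12$ and
\begin{equation}\label{fact}
\mathcal H:=\Psi^TH_{v+w}(x)\Psi=(I+K)D+\mathcal R,\qquad\|K\|\le\tfrac12,\quad\|\mathcal R\|\le CM.
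\end{equation}

Let $S=\{n:\min_j\|x+n\alpha-c_j\|\le r\}$. It is a union of clusters $\{n+n_1,\dots,n+n_{2\omega}\}$ with $x+n\alpha\equiv c_1+\delta$ and $|\delta|\le r$. Distinct clusters are at least $r^{-1/\tau}/C$ apart, and the entries of $\mathcal H$ decay exponentially off the diagonal. So $\mathcal H_{SS}$ is a direct sum of blocks \eqref{block}, up to an error of norm at most $M^2$.

Let $\mathcal D$ multiply by $|\delta|+M$ on each cluster. Then $\|\mathcal H_{SS}^{-1}\mathcal D\|\le3\Lambda$. By \eqref{fact} and the symmetry of $\mathcal H$, we also have $\|\mathcal D^{-1}\mathcal H_{SS^c}\|\le C$. Hence for $\phi\in\ell^2(\Z)$,
\begin{gather*}
\|\phi_S\|\le3\Lambda\big(M^{-1}\|\mathcal H\phi\|+C\|\phi_{S^c}\|\big),\\
r\|\phi_{S^c}\|\le C\|D\phi\|\le C\big(\|\mathcal H\phi\|+M\|\phi\|\big).
\end{gather*}
Since $\Lambda M/r\to0$, these inequalities imply $\|\phi\|\le C\Lambda M^{-1}\|\mathcal H\phi\|$. Therefore
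\begin{equation}\label{res}
\|H_{v+w}(x)^{-1}\|\le C\Lambda/M\le\varepsilon^{-(1+8\omega\eta)k}\qquad\text{for all }x.
\end{equation}

\emph{Step 5. The label.}
The operators of Step 4 are covariant in $x$. The trace per unit volume of the negative spectral projection is constant along any norm continuous path of uniformly invertible, self-adjoint, covariant operators. Deforming $\Psi$ to $I$, we see that this trace for $\mathcal H$ equals $\mathcal N(0)$ for $H_{v+w}$.

Compressing $\mathcal H$ to $S^c$ changes the trace by $O(r)$, because $S$ has density $O(r)$. On $S^c$, the segment from $\mathcal H$ to $D$ consists of invertible operators, by \eqref{fact} and $M=o(r)$. Consequently
\[
\mathcal N(0)=|\{v_c<0\}|+O(r).
\]
In particular $0<\mathcal N(0)<1$, so $0$ lies in a gap $G_m$. Moreover,
\[
|\{v_c<0\}|\equiv\sum_j\sigma_jc_j\equiv m_*\alpha\bmod1,\qquad m_*=-\sum_{i=1}^\omega(n_{i+\omega}-n_i),
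\]
and $\omega^2k\le|m_*|\le2\omega^2k$. Since $\|(m-m_*)\alpha\|\le Cr$, either $m=m_*$ or $|m-m_*|\ge r^{-1/\tau}/C$. In both cases $|m|\ge\omega^2k$. By \eqref{res}, the potentials $f_k=\lambda(v+w+E)$ have the required properties.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[\bf Proof of Theorems \ref{main1} and \ref{main2}]
We have $-\ln|G_m|=t-\ln2$. So the two statements follow from Theorems \ref{wind} and \ref{count}, applied to an arbitrary sequence of distinct gaps converging to the given energy.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main3}]
We may assume $(1+\epsilon)(\omega-1)^2<\omega^2$. Choose $\eta<1/(20\omega)$ with $9\omega\eta\le\epsilon$. The set
\[
\mathcal U=\{\lambda v_a:\ \lambda>\lambda_0,\ |a-a^0|<\rho/4\}
\]
is open among real trigonometric polynomials of degree $\omega$, because the zeros of $v_a$ are simple. Let $\mathcal U_n$ consist of those $f\in\mathcal U$ that have a gap with
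\[
|m|>n,\qquad|G_m|>|\widehat f_\omega|^{-(1+9\omega\eta)|m|/\omega^2}.
\]
Under a small perturbation of $f$, a gap keeps its label and almost keeps its length. So $\mathcal U_n$ is open. It is dense in $\mathcal U$ by Theorem \ref{constr}.

Let $f\in\bigcap_n\mathcal U_n$, and let $E$ be an accumulation point of these gaps. Herman's bound \cite{Herman} gives $L(E)\ge\ln|\widehat f_\omega|>0$. Hence $\gamma(E)\le(1+\epsilon)L(E)/\omega^2$. Theorem \ref{main2} now excludes $\omega(E)\le\omega-1$. On the other hand, $L(E,y)\le2\pi\omega|y|+C$ for all $y$, so $\omega(E)\le\omega$ by convexity.
\end{proof}

The last two proofs use the following consequence of compactness. Suppose $K\subset\Sigma$ is compact and $\gamma(E)>\gamma_0$ on $K$. Then $|G_m|\le e^{-\gamma_0|m|}$ for all but finitely many gaps with an endpoint in $K$.

\begin{proof}[\bf Proof of Theorem \ref{main4}]
We use the argument of Sorets and Spencer \cite{SS}. All constants depend only on $f$. Let $f$ be analytic near $\{|\Im z|\le h\}$, let $|\lambda|$ be large, and let $E\in\Sigma$. Then $E/\lambda$ lies in a fixed compact interval. Since $f$ is nonconstant, there is $y\in[h/4,h/2]$ such that $|f(x+iy)-E/\lambda|\ge1/C$ for all $x$. Hence
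\[
L(E,y)\ge\ln|\lambda|-C,\qquad L(E,h)\le\ln|\lambda|+C .
\]
Convexity gives $L(E)\ge\ln|\lambda|-C$ and $\omega(E)\le C$, with a larger $C$. If $\ln|\lambda|\ge C'(1+\beta(\alpha))$ with $C'$ large, Theorem \ref{main1} yields $\gamma(E)>\ln|\lambda|/C'$ on all of $\Sigma$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main5}]
By \cite{Global}, a typical $f$ has no critical energies. The subcritical and supercritical energies then form two relatively open sets that partition $\Sigma$, so both sets are compact. It is proved in \cite{LYZZ} that, for $\beta(\alpha)=0$ and typical $f$, the gaps with a subcritical endpoint satisfy $|G_m|\le Ce^{-c|m|}$. On the supercritical part, $L(E)$ is bounded away from zero and $\omega(E)$ is bounded above. So Theorem \ref{main2} covers the remaining gaps.
\end{proof}

\appendix
\section{Approximate eigenfunctions at prescribed phases}

\begin{proof}[\bf Proof of Lemma \ref{fixed}]
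Put $\varrho(l)=\vartheta\mu^{|l|}|l|^{-2B}$ for $l\ne0$. The unknowns are $a-c$ and the values $\psi_j(l)$ for $l\ne0$, subject to $|a-c|\le\rho$ and $|\psi_j(l)|\le\varrho(l)$. We set $\psi_j(0)=1$ and use the norm
\[
|a-c|+\sup_{j,\,l\ne0}|\psi_j(l)|/\varrho(l).
\]
Let $\mathcal E_j=H_{v_a}(c_j)\psi_j$. We impose one equation for each pair $(j,l)$.

For $l=0$, write $v_a(c_j)=(c_j-a_j)g_j(a,c)$, where $g_j$ is smooth and bounded away from zero. We impose $\mathcal E_j(0)=0$, that is,
\begin{equation}\label{e1}
a_j-c_j=\varepsilon\big(\psi_j(1)+\psi_j(-1)\big)/g_j(a,c).
\end{equation}

Let $l\ne0$. If $\|a^0_j+l\alpha-a^0_i\|>10\rho$ for all $i$, then $|v_a(c_j+l\alpha)|\ge1/C$. We impose $\mathcal E_j(l)=0$, that is,
\begin{equation}\label{e2}
\psi_j(l)=-\varepsilon\big(\psi_j(l+1)+\psi_j(l-1)\big)/v_a(c_j+l\alpha).
\end{equation}

Otherwise there is exactly one $i$ with $\|a^0_j+l\alpha-a^0_i\|\le10\rho$. Write $c_j+l\alpha\equiv c_i+\delta$ with $|\delta|\le12\rho$. Put
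\[
R=\lfloor|l|/2\rfloor,\qquad q_p=\int_0^1v_a'(c_i+p\alpha+s\delta)\,ds .
\]
Then $|q_0|\ge1/C$. Green's identity reads
\begin{equation}\label{gi}
\sum_{|p|\le R}\big(\psi_i(p)\mathcal E_j(l+p)-\psi_j(l+p)\mathcal E_i(p)\big)=\delta\sum_{|p|\le R}q_p\psi_i(p)\psi_j(l+p)+\varepsilon W,
\end{equation}
where
\[
W=\sum_\pm\big(\psi_i(\pm R)\psi_j(l\pm(R+1))-\psi_i(\pm(R+1))\psi_j(l\pm R)\big).
\]
We replace the small divisor $1/\delta$ by $\chi_l(\delta)=\delta/\max(\delta^2,\kappa^2|l|^{-2B})$, and impose
\begin{equation}\label{e3}
\psi_j(l)=-\frac1{q_0}\Big(\sum_{0<|p|\le R}q_p\psi_i(p)\psi_j(l+p)+\varepsilon\chi_l(\delta)W\Big).
\end{equation}

We check that these equations define a contraction. Note that $\varepsilon/\mu=\vartheta^2$. The right side of \eqref{e1} is $O(\varepsilon)$, and that of \eqref{e2} is at most $C\vartheta\varrho(l)$. In \eqref{e3} we have $|l+p|\ge|l|/2$, so
\[
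\sum_{0<|p|\le R}\varrho(p)\varrho(l+p)\le C\vartheta\varrho(l).
\]
Each term of $W$ is a product $\psi_i(p)\psi_j(p')$ with $|p|+|p'|\ge|l|-1$ and $|p|,|p'|\ge|l|/2-1$. Hence
\[
|\varepsilon W|\le C\vartheta^2\mu^{|l|}|l|^{-4B}=C\vartheta\varrho(l)|l|^{-2B}.
\]
The size and the Lipschitz constant of $\chi_l$ are at most $C|l|^{2B}$. So the right side of \eqref{e3} is also at most $C\vartheta\varrho(l)$.

All right sides have degree at most two in $\psi$, and their other coefficients are uniformly Lipschitz in $(a,c)$. The same estimates therefore show that the map defined by \eqref{e1}, \eqref{e2} and \eqref{e3} is $C\vartheta$-Lipschitz, both in the unknowns and in $c$. For small $\varepsilon$ it has a unique fixed point. This proves (i) and (ii).

For (iii), let $\varpi(l)=\mu^{k+||l|-k|}$ and $X=\sup_{j,l}|\mathcal E_j(l)|/\varpi(l)$. By (ii), $X$ is finite. Only the pairs $(j,l)$ governed by \eqref{e3} can have $\mathcal E_j(l)\ne0$. For them, the right side of \eqref{gi} equals $\varepsilon(1-\delta\chi_l(\delta))W$. By nonresonance this vanishes for $|l|<k$, and for $|l|\ge k$ it is at most $C\vartheta\varpi(l)$. We also have
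\[
\varpi(l+p)\le\mu^{-|p|}\varpi(l),\qquad\varpi(p)\le\mu^{-|l+p|}\varpi(l).
\]
Solving \eqref{gi} for $\mathcal E_j(l)$ thus gives $X\le C\vartheta X+C\vartheta$. So $X\le1$.
\end{proof}

\end{document}
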